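# The quaternionic Goldberg conjecture: a proof for compact manifolds and a complete counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Einstein 8-manifold whose metric is induced by a closed $\mathrm{Sp}(2)\mathrm{Sp}(1)$ 4-form is quaternion-Kähler, whatever the sign of the scalar curvature. The same holds for complete manifolds of finite volume. We also construct a complete homogeneous Einstein example in which the 4-form is closed but not parallel.

## 1. Introduction

An $\mathrm{Sp}(2)\mathrm{Sp}(1)$-structure on a connected 8-manifold $M$ is a smooth 4-form that can be written locally as $\Omega=\frac12(\omega_1^2+\omega_2^2+\omega_3^2)$, where
$$
\omega_1=e^{12}+e^{34}+e^{56}+e^{78},\quad
\omega_2=e^{13}+e^{42}+e^{57}+e^{86},\quad
\omega_3=e^{14}+e^{23}+e^{58}+e^{67}.
$$
Such a coframe is called *adapted*. It is orthonormal for a metric $g$ determined by $\Omega$. The structure is *quaternion-Kähler* if $\nabla\Omega=0$, and $g$ is then Einstein [B, Ch. 14].

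In dimensions $4n\ge12$, Swann [Sw] showed that $d\Omega=0$ implies $\nabla\Omega=0$. In dimension 8 there are compact examples with $\Omega$ closed and not parallel [Sa, CM, CMS], but these are not Einstein. The *quaternionic Goldberg conjecture*, as formulated by Fowdar [F], asserts that
$$
d\Omega=0\ \text{ and }\ \mathrm{Ric}=\lambda g\quad\Longrightarrow\quad\nabla\Omega=0 .
$$

The best previous result is Fowdar's analogue [F] of Sekigawa's theorem [Se] on almost Kähler manifolds. He proves the conjecture for compact $M$ when $\lambda\ge0$, and more generally when $\lambda>-\frac7{24}|T|^2$ at every point where the intrinsic torsion $T$ is non-zero. To our knowledge no counterexample was known, even locally. The lack of one is pointed out in [AF+].

We remove all restrictions on $\lambda$.

**Theorem A.** *Let $(M^8,\Omega)$ be a compact $\mathrm{Sp}(2)\mathrm{Sp}(1)$-manifold with $d\Omega=0$ and $\mathrm{Ric}=\lambda g$, for any $\lambda\in\mathbb R$. Then $\nabla\Omega=0$.*

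**Theorem B.** *Theorem A remains true if $M$ is only assumed complete, provided the geodesic balls $B_r$ about some point satisfy one of the following conditions as $r\to\infty$:*

1. *$\int_{B_r}|\nabla\Omega|^2=O(r^2)$;*
2. *$\operatorname{vol}B_r=O(r^2)$, which holds in particular if $M$ has finite volume;*
3. *$\lambda=0$ and $\operatorname{vol}B_r=O(r^4)$.*

Completeness alone is not enough.

**Theorem C.** *There is a simply connected 8-dimensional Lie group with a left-invariant $\mathrm{Sp}(2)\mathrm{Sp}(1)$-structure such that $d\Omega=0$, $\mathrm{Ric}=-8g$ and $\nabla\Omega\ne0$.*

The main new ingredient is an identity that expresses a divergence as a sum of squares and does not contain $\lambda$ (Proposition 4). The vanishing of these squares does not force $T=0$ algebraically. It leaves an exceptional type of torsion, which we exclude by a local argument (Proposition 5).

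Our formalism is a version of triality, which Witt [W] applied to these structures. The existence of a second useful identity, besides Fowdar's, is suggested by Homma's Weitzenböck formulas on quaternion-Kähler manifolds [H]. The cubic correction term $Y$ in Section 4 is, up to a factor, the one found in [F]. We use no result of [F] and no computer calculation.

We use the following two results of Swann [Sw] in dimension 8; see also [F, §2].

* **(S1)** If $d\Omega=0$, the intrinsic torsion lies in an irreducible $\mathrm{Sp}(2)\mathrm{Sp}(1)$-module of dimension 64.
* **(S2)** If $d\Omega=0$ and $\omega_1,\omega_2,\omega_3$ generate a differential ideal, then $\nabla\Omega=0$.

**Conventions.** Repeated indices are summed, with ranges
$$
a,b,c,d,e\in\{1,2,3\},\qquad p,q,r,s\in\{4,\dots,8\},\qquad i,j,k,\alpha,\beta,\gamma,\delta,\mu,\rho\in\{1,\dots,8\}.
$$
Norms and inner products of tensors are full index sums. In particular $\langle A,B\rangle=\operatorname{tr}(A^TB)$ for matrices. We identify vectors with 1-forms, and $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. In Sections 2–6 we assume $d\Omega=0$ and $\mathrm{Ric}=\lambda g$.

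## 2. Curvature and triality

Identify $\mathbb R^8$ with $\mathbb H^2$ so that $\omega_a=\langle J_a\cdot,\cdot\rangle$, where the $J_a$ are right multiplications and $J_1J_2=J_3$. Let $\Gamma_4,\dots,\Gamma_8$ be left multiplication by
$$
\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \begin{pmatrix}0&x\\ \bar x&0\end{pmatrix}\quad(x=1,\mathbf i,\mathbf j,\mathbf k).
$$
These are anticommuting symmetric involutions. They commute with the $J_a$, and their product is $\pm1$. The 64 products
$$
\{1,J_a\}\cdot\{1,\ \Gamma_p,\ \Gamma_p\Gamma_q\ (p<q)\}\tag{2.1}
$$
form an orthogonal basis of $\operatorname{End}\mathbb R^8$. The group $\mathrm{Sp}(2)\mathrm{Sp}(1)$ acts on $\operatorname{span}(J_a)\oplus\operatorname{span}(\Gamma_p)$ through a surjection onto $\mathrm{SO}(3)\times\mathrm{SO}(5)$. Expressions in which all indices are contracted are therefore globally defined on $M$.

Put $A_a=J_a$ and $A_p=\Gamma_p$, and define
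$$
\tau_{\alpha\beta}=A_\alpha^TA_\beta=\delta_{\alpha\beta}+\sigma_{\alpha\beta}.
$$
Then $\sigma_{\alpha\beta}=-\sigma_{\beta\alpha}=-\sigma_{\alpha\beta}^T$. Explicitly,
$$
\sigma_{ab}=-\epsilon_{abc}J_c,\qquad\sigma_{ap}=-J_a\Gamma_p,\qquad\sigma_{pq}=\Gamma_p\Gamma_q\quad(p\ne q).
$$
The $\sigma_{\alpha\beta}$ with $\alpha<\beta$ form an orthogonal basis of $\mathfrak{so}(8)$, each of squared norm 8. The $\sigma_{ab}$ and $\sigma_{pq}$ span $\mathfrak{sp}(1)\oplus\mathfrak{sp}(2)$. For every skew matrix $\ell$,
$$
[-\tfrac14\ell_{\alpha\beta}\sigma_{\alpha\beta},\,\sigma_{\gamma\delta}]=\ell_{\gamma\mu}\sigma_{\mu\delta}+\ell_{\delta\mu}\sigma_{\gamma\mu}.\tag{2.2}
$$

For a 2-form $\eta$ and a skew endomorphism $A$, write $\eta[A]=\frac12\eta(e_i,Ae_i)$. Then
$$
(u\wedge v)[A]=\langle Au,v\rangle,\qquad du[A]=\langle\nabla_{e_i}u,Ae_i\rangle,\qquad\eta=\tfrac18\eta[\sigma_{\alpha\beta}]\langle\sigma_{\alpha\beta}\cdot,\cdot\rangle .
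$$

In an adapted frame write $\nabla=d-\frac14\theta_{\alpha\beta}\sigma_{\alpha\beta}$, with $\theta$ a skew matrix of 1-forms. By (2.2),
$$
R=-\tfrac14\Theta_{\alpha\beta}\sigma_{\alpha\beta},\qquad\Theta_{\alpha\beta}=d\theta_{\alpha\beta}-\theta_{\alpha\mu}\wedge\theta_{\mu\beta}.
$$
Define
$$
K_{\alpha\beta\gamma\delta}=\Theta_{\gamma\delta}[\sigma_{\alpha\beta}]=-\tfrac18\langle R(e_i,\sigma_{\alpha\beta}e_i)e_k,\sigma_{\gamma\delta}e_k\rangle .
$$
This is skew in each pair of indices and symmetric under exchange of the pairs. Let $K'_{\alpha\beta\gamma\delta}$ be the vector whose inner product with $X$ is given by the last formula with $\nabla_XR$ in place of $R$. By (2.2),
$$
\operatorname{grad}K_{\alpha\beta\gamma\delta}=K'_{\alpha\beta\gamma\delta}+\theta_{\alpha\mu}K_{\mu\beta\gamma\delta}+\theta_{\beta\mu}K_{\alpha\mu\gamma\delta}+\theta_{\gamma\mu}K_{\alpha\beta\mu\delta}+\theta_{\delta\mu}K_{\alpha\beta\gamma\mu}.\tag{2.3}
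$$

**Lemma 1.** *Let $C_{ijk}$ be skew in $j,k$, with vanishing cyclic sum and $C_{iik}=0$. Then $C_{ijk}\langle e_j,\sigma_{\alpha\beta}e_k\rangle A_\alpha e_i=0$ for every $\beta$.*

*Proof.* Let $m_i$ be the matrix whose $\alpha$-th column is $A_\alpha e_i$. Then $(m_j^Tm_k)_{\alpha\beta}=\langle e_j,\tau_{\alpha\beta}e_k\rangle$. Hence $m_j^Tm_k+m_k^Tm_j=2\delta_{jk}$, and consequently also $m_jm_k^T+m_km_j^T=2\delta_{jk}$.

It follows that $m_im_j^Tm_k$ is totally skew for distinct $i,j,k$. It equals $m_k$ if $i=j$, and $-m_j$ if $i=k\ne j$. So $C_{ijk}m_im_j^Tm_k=0$. Now take the $\beta$-th column. ∎

**Lemma 2.** *The tensor $K$ satisfies the first Bianchi identity, and*
$$
K_{\alpha\beta\alpha\delta}=2\lambda\delta_{\beta\delta},\qquad A_\alpha K'_{\alpha\beta\gamma\delta}=0.\tag{2.4}
$$

*Proof.* The curvature tensor of the unit sphere, which has $\lambda=7$, gives $K_{\alpha\beta\gamma\delta}=2(\delta_{\alpha\gamma}\delta_{\beta\delta}-\delta_{\alpha\delta}\delta_{\beta\gamma})$. By linearity, it suffices to prove the two algebraic assertions when $R$ is a Weyl tensor.

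In that case apply Lemma 1 to $C_{ijk}=\langle R(e_j,e_k)e_i,X\rangle$. This gives $\Theta_{\alpha\beta}(X,e_i)A_\alpha e_i=0$ for all $X$, that is,
$$
K_{\alpha\beta\gamma\delta}A_\alpha A_\gamma^TA_\delta=0 .
$$
The product $A_\alpha A_\gamma^TA_\delta$ is totally skew for distinct indices. It equals $A_\delta$ if $\alpha=\gamma$, and $-A_\gamma$ if $\alpha=\delta\neq\gamma$. The 56 products with $\alpha<\gamma<\delta$ and the eight $A_\alpha$ are, up to sign, the basis (2.1). Their coefficients therefore vanish. This gives the Bianchi identity and $K_{\alpha\beta\alpha\delta}=0$.

For the last assertion, apply Lemma 1 to $C_{ijk}=\langle(\nabla_{e_i}R)(e_j,e_k),\sigma_{\gamma\delta}\rangle$. Its cyclic sum vanishes by the second Bianchi identity. Its trace vanishes because an Einstein metric has divergence-free curvature. ∎

We often use the first Bianchi identity in the form
$$
K_{\alpha\beta\gamma\delta}\,w_{\beta\delta}=\tfrac12K_{\alpha\gamma\beta\delta}\,w_{\beta\delta}\qquad\text{for skew }w.\tag{2.5}
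$$

## 3. The torsion

Put $t_{ap}=\theta_{ap}$. The canonical connection and the intrinsic torsion are
$$
D=d-\tfrac14(\theta_{ab}\sigma_{ab}+\theta_{pq}\sigma_{pq}),\qquad T=\nabla-D=-\tfrac12t_{ap}\otimes\sigma_{ap}.
$$
The function $\nu=\langle t_{ap},t_{ap}\rangle=\frac12|T|^2$ is a positive constant multiple of $|\nabla\Omega|^2$.

The equivariant maps $t\mapsto(J_at_{ap})_p$ and $t\mapsto(\Gamma_pt_{ap})_a$ have targets of dimensions 40 and 24. By (S1) and Schur's lemma,
$$
J_at_{ap}=0,\quad\Gamma_pt_{ap}=0,\qquad\text{and hence}\qquad\tau_{\alpha a}t_{ap}=0,\quad\tau_{\alpha p}t_{ap}=0.\tag{3.1}
$$
Multiplying the first relation by $J_1,J_2,J_3$ gives
$$
J_at_{bp}-J_bt_{ap}=-\epsilon_{abc}t_{cp}.\tag{3.2}
$$

To calculate at a point, we use an adapted frame that is *normal* there, meaning that $\theta_{ab}=\theta_{pq}=0$ at the point. At that point define endomorphisms $S_{ap}$ by $S_{ap}X=D_Xt_{ap}$. They are the components of $Dt$, and (3.1) and (3.2) hold with $S$ in place of $t$. For every vector field $U$, (3.1) gives
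$$
\operatorname{div}U=\operatorname{tr}DU-\tfrac12\langle\sigma_{ap}U,t_{ap}\rangle=\operatorname{tr}DU .
$$

Introduce the quadratic tensors
$$
G_{apbq}=\langle t_{ap},t_{bq}\rangle,\quad Q_{ab}=G_{apbp},\quad V_{pq}=G_{apaq},\quad N_{abpq}=G_{apbq}-G_{bpaq},
$$
so that $\operatorname{tr}Q=\operatorname{tr}V=\nu$. Also put
$$
F_{cabq}=K_{cabq},\qquad h_{bq}=K_{abaq},
$$
$$
\Lambda_{\alpha\beta bq}=\langle S_{bq},\sigma_{\alpha\beta}\rangle=-\operatorname{div}(\sigma_{\alpha\beta}t_{bq}),\qquad L_{apbq}=\Lambda_{apbq}.
$$

**Lemma 3.** *The following identities hold.*

* **(a)** $\Lambda_{cabq}=K_{cabq}$, $\ \Lambda_{prbq}=K_{prbq}$, $\ K_{apbq}=L_{apbq}-2G_{apbq}$ *and* $\operatorname{tr}S_{bq}=-h_{bq}$.
* **(b)** $L_{apbq}$ *is symmetric and trace-free in $(a,b)$, and also in $(p,q)$.*
* **(c)** $K_{abpq}=-2N_{abpq}$, $\ K_{apaq}=-2V_{pq}$ *and* $K_{abad}=2\lambda\delta_{bd}+2Q_{bd}$.
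* **(d)** $\langle t_{br},\sigma_{ca}t_{bq}\rangle=N_{carq}$.
* **(e)** *The tensor $B_{cabd}=\langle t_{dq},\sigma_{ca}t_{bq}\rangle$ is skew in each pair, $B_{cacd}=Q_{ad}$, and*
$$
\kappa:=K_{cabd}B_{cabd}=2\lambda\nu+8|Q|^2-2\nu^2 .
$$

*Proof.* (a) At the point we have $\Theta_{bq}=dt_{bq}$, so
$$
K_{\alpha\beta bq}=\langle\nabla_{e_i}t_{bq},\sigma_{\alpha\beta}e_i\rangle=\Lambda_{\alpha\beta bq}+\tfrac12\langle t_{bq},\sigma_{cr}\sigma_{\alpha\beta}t_{cr}\rangle .
$$
If $\alpha,\beta\le3$, then $\sigma_{\alpha\beta}$ commutes with $\Gamma_r$. If $\alpha,\beta\ge4$, it commutes with $J_c$. In both cases the last term vanishes by (3.1). In the mixed case, $\sigma_{cr}\sigma_{ap}t_{cr}=J_cJ_a\Gamma_r\Gamma_pt_{cr}=-4t_{ap}$. Finally, taking the trace of $\tau_{ba}S_{aq}=0$ gives $\operatorname{tr}S_{bq}=K_{baaq}=-h_{bq}$.

(b) We have $L_{apbq}=\operatorname{tr}(\Gamma_pJ_aS_{bq})$, so both traces vanish by (3.1). By (a), $L_{apbq}=L_{bqap}$. By (3.2),
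$$
L_{apbq}-L_{bpaq}=-\epsilon_{abc}\operatorname{tr}(\Gamma_pS_{cq}).
$$
The left side is skew in $p,q$, so it suffices to show that the right side is symmetric in $p,q$.

Fix $p\ne q$ and let $r,s,s'$ be the other three indices. Multiply $\Gamma_4S_{c4}+\dots+\Gamma_8S_{c8}=0$ by $\Gamma_p\Gamma_q$, and use $\Gamma_4\cdots\Gamma_8=\pm1$. This gives
$$
\Gamma_pS_{cq}-\Gamma_qS_{cp}=\pm(\sigma_{ss'}S_{cr}+\sigma_{s'r}S_{cs}+\sigma_{rs}S_{cs'}).
$$
By (a), the trace of the right side is $\mp(K_{ss'cr}+K_{s'rcs}+K_{rscs'})$, which vanishes by the Bianchi identity.

(c) Use (a), (b), the Bianchi identity $K_{abpq}=K_{apbq}-K_{aqbp}$, and (2.4).

(d) By (3.2) and (3.1), $\langle t_{br},J_et_{bq}\rangle=-\epsilon_{ebd}G_{brdq}$. Multiply by $-\epsilon_{cae}$.

(e) Skewness is clear. By (3.1), $\sigma_{ca}t_{cq}=t_{aq}$, which gives the contraction. An element of $\Lambda^2\mathbb R^3\otimes\Lambda^2\mathbb R^3$ is determined by its contraction. Two elements with symmetric contractions $P,P'$ have inner product $4\langle P,P'\rangle-\operatorname{tr}P\operatorname{tr}P'$. Take $P=2\lambda\delta+2Q$ and $P'=Q$. ∎

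## 4. The divergence identities

Define the trace-free parts
$$
F^\circ_{cabq}=F_{cabq}-\tfrac12(\delta_{cb}h_{aq}-\delta_{ab}h_{cq}),\quad G^\circ_{apbq}=G_{apbq}-\tfrac13\delta_{ab}V_{pq},\quad Q^\circ_{ab}=Q_{ab}-\tfrac\nu3\delta_{ab}.
$$
Their norms are
$$
|F^\circ|^2=|F|^2-|h|^2,\qquad|G^\circ|^2=|G|^2-\tfrac13|V|^2,\qquad|Q^\circ|^2=|Q|^2-\tfrac13\nu^2.\tag{4.1}
$$
Consider the globally defined vector fields
$$
X_1=K_{\alpha abq}\,\tau_{\alpha a}t_{bq},\qquad X_2=K_{\alpha baq}\,\tau_{\alpha a}t_{bq},\qquad Y=G_{aqbp}\,\sigma_{ap}t_{bq},
$$
and put $W=2X_2-3X_1-8Y$ and $W_0=X_1+4Y$.

**Proposition 4.** *We have*
$$
\operatorname{div}W=\mathcal E:=2|F^\circ|^2+|L|^2+12|G^\circ|^2+12|Q^\circ|^2\tag{4.2}
$$
*and*
$$
-\operatorname{div}W_0=2\lambda\nu+\mathcal H,\qquad\mathcal H:=|F|^2+|L|^2+4|G|^2+2|N|^2+8|Q^\circ|^2+\tfrac23\nu^2.\tag{4.3}
$$
*Moreover $|W|\le C\nu^{1/2}\mathcal E^{1/2}$ and $|W_0|\le C\mathcal H^{3/4}$ for a universal constant $C$.*

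Identity (4.3) is a pointwise form of Fowdar's integral formula. We need it only for Theorem B. Identity (4.2) is new.

*Proof.* Work at a point, in a normal frame. There $\theta_{ap}=-\theta_{pa}=t_{ap}$ are the only non-zero connection forms, and $A_\alpha\theta_{\alpha\mu}=0$ by (3.1).

Pair (2.3) with $\tau_{\alpha\rho}U=A_\alpha^TA_\rho U$ and sum over $\alpha$. The term $K'$ drops out by (2.4), and the term $\theta_{\alpha\mu}K_{\mu\beta\gamma\delta}$ drops out because $A_\alpha\theta_{\alpha\mu}=0$. Hence
$$
\begin{aligned}
\operatorname{div}(K_{\alpha\beta\gamma\delta}\tau_{\alpha\rho}U)={}&K_{\alpha\beta\gamma\delta}\operatorname{div}(\tau_{\alpha\rho}U)\\
&+\langle\theta_{\beta\mu}K_{\alpha\mu\gamma\delta}+\theta_{\gamma\mu}K_{\alpha\beta\mu\delta}+\theta_{\delta\mu}K_{\alpha\beta\gamma\mu},\ \tau_{\alpha\rho}U\rangle.
\end{aligned}\tag{4.4}
$$
By Lemma 3(a) and (3.1),
$$
\operatorname{div}(\tau_{ca}t_{bq})=-\delta_{ca}h_{bq}-F_{cabq},\qquad\operatorname{div}(\tau_{pa}t_{bq})=L_{apbq},\qquad\langle t_{ar},\tau_{\alpha a}U\rangle=2\delta_{\alpha a}\langle t_{ar},U\rangle .
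$$
Set
$$
Z_1=K_{parq}\langle t_{br},\sigma_{pa}t_{bq}\rangle,\qquad Z_2=-K_{pabd}\langle t_{dq},\sigma_{pa}t_{bq}\rangle,\qquad Z=Z_1+Z_2+4\langle G,L\rangle .
$$

**The field $X_1$.** Split the sum over $\alpha$ into $\alpha=c$ and $\alpha=p$, and use Lemma 3. The four terms of (4.4) are, in order,
$$
\begin{aligned}
K_{\alpha abq}\operatorname{div}(\tau_{\alpha a}t_{bq})&=-|F|^2-|L|^2+2\langle G,L\rangle,\\
K_{\alpha rbq}\langle t_{ar},\tau_{\alpha a}t_{bq}\rangle&=2K_{arbq}G_{arbq}=2\langle G,L\rangle-4|G|^2,\\
K_{\alpha arq}\langle t_{br},\tau_{\alpha a}t_{bq}\rangle&=-2|N|^2+Z_1,\\
-K_{\alpha abd}\langle t_{dq},\tau_{\alpha a}t_{bq}\rangle&=-\kappa+Z_2 .
\end{aligned}
$$
Therefore
$$
\operatorname{div}X_1=-|F|^2-|L|^2-4|G|^2-2|N|^2-\kappa+Z.\tag{4.5}
$$

**The field $X_2$.** Write $\tau_{\alpha a}=\delta_{\alpha a}+\sigma_{\alpha a}$. The expression $\langle t_{br},\sigma_{\alpha a}t_{bq}\rangle$ is skew in $r,q$, and $\langle t_{dq},\sigma_{\alpha a}t_{bq}\rangle$ is skew in $b,d$, so (2.5) applies to both. It also gives $K_{cbaq}F_{cabq}=\frac12|F|^2$. The four terms of (4.4) are
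$$
\begin{aligned}
K_{\alpha baq}\operatorname{div}(\tau_{\alpha a}t_{bq})&=-|h|^2-\tfrac12|F|^2-|L|^2+2\langle G,L\rangle,\\
K_{\alpha raq}\langle t_{br},\tau_{\alpha a}t_{bq}\rangle&=-2|V|^2+\tfrac12(-2|N|^2+Z_1),\\
K_{\alpha brq}\langle t_{ar},\tau_{\alpha a}t_{bq}\rangle&=2K_{abrq}G_{arbq}=-2|N|^2,\\
-K_{\alpha bad}\langle t_{dq},\tau_{\alpha a}t_{bq}\rangle&=-2\lambda\nu-2|Q|^2+\tfrac12(-\kappa+Z_2).
\end{aligned}
$$
Therefore
$$
\operatorname{div}X_2=-|h|^2-\tfrac12|F|^2-|L|^2-2|V|^2-3|N|^2-2\lambda\nu-2|Q|^2-\tfrac12\kappa+\tfrac12Z.\tag{4.6}
$$

**The field $Y$.** By Lemma 3(b),
$$
\operatorname{div}Y=-\langle G,L\rangle+\langle S_{aq}\sigma_{ap}t_{bq},t_{bp}\rangle+\langle S_{bp}\sigma_{ap}t_{bq},t_{aq}\rangle.\tag{4.7}
$$
Since $\sigma_{ap}S_{aq}=0$ and $\sigma_{ap}S_{bp}=0$, we may replace each $S$ here by $S-S^T$. Since $\sigma_{ap}t_{bp}=0$ and $\sigma_{ap}t_{aq}=0$, we may then replace $(S-S^T)\sigma_{ap}$ by the commutator $[S-S^T,\sigma_{ap}]$.

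Now $S_{bq}-S_{bq}^T=\frac18\Lambda_{\alpha\beta bq}\sigma_{\alpha\beta}$. By (2.2), the last two terms of (4.7) are
$$
\begin{aligned}
&-\tfrac12\big\langle(\Lambda_{acaq}\sigma_{cp}+\Lambda_{araq}\sigma_{rp}+\Lambda_{pcaq}\sigma_{ac}+\Lambda_{praq}\sigma_{ar})t_{bq},\ t_{bp}\big\rangle,\\
&-\tfrac12\big\langle(\Lambda_{prbp}\sigma_{ar}+\Lambda_{pcbp}\sigma_{ac}+\Lambda_{arbp}\sigma_{rp}+\Lambda_{acbp}\sigma_{cp})t_{bq},\ t_{aq}\big\rangle .
\end{aligned}
$$
In each line the first summand contributes zero by (3.1). The second vanishes because $L$ is trace-free, and the third because $L$ is symmetric. After renaming indices and using (2.5), the remaining terms are
$$
-\tfrac12K_{praq}\langle t_{br},\sigma_{pa}t_{bq}\rangle=-\tfrac14Z_1,\qquad\tfrac12K_{pbad}\langle t_{dq},\sigma_{pa}t_{bq}\rangle=-\tfrac14Z_2 .
$$
Thus
$$
\operatorname{div}Y=-\tfrac14Z.\tag{4.8}
$$

**The combinations.** Equations (4.5) and (4.8), with Lemma 3(e), give (4.3). In $\operatorname{div}W$ the terms $Z$ and $|N|^2$ cancel, leaving
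$$
\operatorname{div}W=2|F|^2-2|h|^2+|L|^2+12|G|^2-4|V|^2-4\lambda\nu-4|Q|^2+2\kappa .
$$
By Lemma 3(e), the last three terms add up to $12|Q|^2-4\nu^2$. Now (4.2) follows from (4.1).

**The bounds.** Using Lemma 3, (2.5), $\sigma_{ba}t_{bq}=t_{aq}$ and $\sigma_{ap}t_{aq}=0$, we obtain
$$
\begin{aligned}
W&=2h_{bq}t_{bq}-2F_{cabq}\sigma_{ca}t_{bq}+(6G_{apbq}-12G_{aqbp}-L_{apbq})\sigma_{ap}t_{bq}\\
&=-2F^\circ_{cabq}\sigma_{ca}t_{bq}+(6G^\circ_{apbq}-12G^\circ_{aqbp}-L_{apbq})\sigma_{ap}t_{bq}.
\end{aligned}
$$
This gives the bound on $W$. Finally, $|W_0|\le C\nu^{1/2}(|F|+|L|+\nu)\le C'\mathcal H^{3/4}$. ∎

## 5. The equality case

**Proposition 5.** *If $\mathcal E=0$ on an open set, then $t=0$ there.*

*Proof.* Suppose not, and restrict to a small open set on which $t$ is nowhere zero. There
$$
F^\circ=0,\qquad L=0,\qquad G_{apbq}=\tfrac13\delta_{ab}V_{pq},
$$
and in particular $N=0$. In this proof $m,m'\in\{6,7,8\}$.

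**Step 1: a normal form.** The matrix $G$ is a Gram matrix of vectors in $\mathbb R^8$, so $3\operatorname{rank}V\le8$. Rank one is impossible: after a rotation only the $t_{a4}$ could be non-zero, and then $\Gamma_pt_{ap}=0$ would force $t=0$.

So $V$ has constant rank two, and we can choose a smooth adapted frame in which $t_{am}=0$. Put $u_a=t_{a4}$ and $I=\Gamma_4\Gamma_5$. By (3.1),
$$
t_{a5}=Iu_a,\qquad J_au_a=0 .
$$
The operator $I$ is an orthogonal complex structure. It commutes with $J_a$ and $\Gamma_m$, and anticommutes with $\Gamma_4$ and $\Gamma_5$. By the form of $G$, the six vectors $u_a,Iu_a$ are mutually orthogonal and have the same squared length $f>0$. In particular $Q_{ab}=2f\delta_{ab}$.

We regard each tangent space as a Hermitian vector space, with $i$ acting as $I$ and Hermitian product $(\cdot,\cdot)$. The $J_a$ are then complex linear, and $(u_a,u_b)=f\delta_{ab}$. We need two algebraic facts.

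*(i) The vectors $J_bu_a$ span the tangent space over $\mathbb R$.*

By (3.2) their span contains the $u_a$, so it is a quaternionic subspace. Suppose it has dimension 4, and choose a unit vector $y$ in it orthogonal to the $u_a$ over $\mathbb R$. Then $u_a=\sqrt f\,P_{ab}J_by$ with $P\in\mathrm O(3)$. The relation $J_au_a=0$ says that $P$ is symmetric and trace-free. This is impossible, because its three eigenvalues would be $\pm1$.

*(ii) If $x$ is a unit vector with $(x,u_a)=0$ for all $a$, then $J_1x,J_2x,J_3x$ are linearly independent over $\mathbb C$.*

By (3.2),
$$
(J_cu_a,u_a)=(J_au_c,u_a)-\epsilon_{cad}(u_d,u_a)=0 .
$$
The complex trace of $J_c$ is zero, since $J_c$ is a commutator. Computing this trace in the unitary basis $x,u_a/\sqrt f$ gives $(J_cx,x)=0$ for every $c$. Hence $(J_ax,J_bx)=\delta_{ab}$.

**Step 2: $\theta_{4m}=\theta_{5m}=0$.** Since $t_{am}=0$,
$$
\Theta_{am}=-u_a\wedge\theta_{4m}-Iu_a\wedge\theta_{5m}.
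$$
By Lemma 3(a), $\Theta_{am}[\sigma_{bq}]=K_{bqam}=0$ for all $b,q$. Thus
$$
\langle\Gamma_qy,\theta_{4m}\rangle+\langle\Gamma_qIy,\theta_{5m}\rangle=0
$$
for $y=J_bu_a$, and hence for all $y$ by (i). So $\theta_{4m}=\Gamma_qI\Gamma_q\theta_{5m}$ for each fixed $q$. Taking $q=4$ and $q=6$ gives $\theta_{4m}=-I\theta_{5m}=I\theta_{5m}$. Both forms therefore vanish.

The matrices $\theta$ and $\Theta$ are thus block diagonal for the partition $\{1,\dots,5\}\cup\{6,7,8\}$. In particular, we can make the frame normal at any given point while keeping $t_{am}=0$ nearby. We use such frames from now on.

**Step 3: $h=0$ and $\lambda=-4f$.** In this step $p,q,r$ range over $\{4,5\}$ only. Lemma 3 and $F^\circ=0$ give
$$
\begin{gathered}
K_{abcd}=(\lambda+2f)(\delta_{ac}\delta_{bd}-\delta_{ad}\delta_{bc}),\qquad K_{apbq}=-2f\delta_{ab}\delta_{pq},\qquad K_{abpq}=0,\\
K_{abcq}=\tfrac12(\delta_{ac}h_{bq}-\delta_{bc}h_{aq}),\qquad K_{rpaq}=h_{ap}\delta_{rq}-h_{ar}\delta_{pq}.
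\end{gathered}
$$
For the last formula, note that (2.4) and Step 2 give $K_{rpap}=-h_{ar}$. In two dimensions this trace determines the tensor.

These formulas hold on an open set, so we can differentiate them using (2.3). We find $K'_{mbcq}=0$ and
$$
\begin{aligned}
K'_{abcq}&=\delta_{ac}\eta_{bq}-\delta_{bc}\eta_{aq},\\
K'_{bpcq}&=\delta_{bc}\xi_{pq}+\delta_{pq}(h_{br}t_{cr}+h_{cr}t_{br})-\tfrac32(h_{bq}t_{cp}+h_{cp}t_{bq}),
\end{aligned}
$$
where
$$
\eta_{bq}=\tfrac12\operatorname{grad}h_{bq}+(\lambda+4f)t_{bq},\qquad\xi_{pq}=-2\delta_{pq}\operatorname{grad}f+\tfrac12(h_{dp}t_{dq}+h_{dq}t_{dp}).
$$

By (2.4), $J_aK'_{abc4}=\Gamma_pK'_{bpc4}$. Multiply this by $\Gamma_4$, and use $\Gamma_pt_{cp}=0$ and $\Gamma_pt_{b4}=\Gamma_4t_{bp}$. With $H_b=h_{b4}+ih_{b5}\in\mathbb C$ and $y_b=\Gamma_4\eta_{b4}$, the result is
$$
J_cy_b=\delta_{bc}\,\zeta+H_bu_c-\tfrac12H_cu_b\tag{5.1}
$$
for some vector $\zeta$ independent of $b,c$.

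Let $z\in\mathbb C^3$ satisfy $z_az_a=0$, and put $J_z=z_aJ_a$ and $u_z=z_au_a$. Then $J_z^2=0$. Multiplying (5.1) by $z_bz_c$ and applying $J_z$ gives
$$
(z_bH_b)\,J_zu_z=0 .
$$
Suppose $H\ne0$. Then the vector-valued quadratic form $z\mapsto J_zu_z$ vanishes on the irreducible cone $z_az_a=0$, so it is a multiple of $z_az_a$. This gives $J_1u_1=J_2u_2=J_3u_3$. These three vectors have sum zero, so $u_a=0$, a contradiction.

Hence $h=0$ throughout the open set. Equation (5.1) with $b\ne c$ now reads $(\lambda+4f)J_c\Gamma_4u_b=0$. Therefore
$$
\lambda=-4f,\tag{5.2}
$$
and $f$ is constant.

**Step 4: $Dt=0$.** Let $q\in\{4,5\}$. We claim that all $\Lambda_{\alpha\beta bq}$ vanish. Indeed, $F=0$ and $L=0$. Step 3 gives $K_{45bq}=0$, and Step 2 gives $K_{4mbq}=K_{5mbq}=0$. Finally $K_{mm'bq}=0$ by Lemma 3(c).

So $S_{b4}$ and $S_{b5}$ are symmetric. Write $S_a=S_{a4}$. Then $S_{a5}=IS_a$ and $S_{am}=0$. Since both $S_a$ and $IS_a$ are symmetric, $S_a$ anticommutes with $I$.

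Differentiating $\langle u_a,u_b\rangle=f\delta_{ab}$ and $\langle u_a,Iu_b\rangle=0$ gives, respectively,
$$
S_au_b+S_bu_a=0,\qquad S_au_b-S_bu_a=0 .
$$
Thus $S_a$ kills every $u_b$ and $Iu_b$. Being symmetric, it takes values in the complex line $\mathbb Cx$, with $x$ as in (ii). For a given vector $X$, write $S_aX=z_ax$. Then $J_aS_a=0$ gives $z_aJ_ax=0$, so $z=0$ by (ii). Hence $Dt=0$.

**Step 5: the contradiction.** The curvature of $D$ is $R^D=-\frac14(\Theta^D_{cd}\sigma_{cd}+\Theta^D_{pq}\sigma_{pq})$, where
$$
\Theta^D_{cd}=\Theta_{cd}-t_{cp}\wedge t_{dp},\qquad\Theta^D_{pq}=\Theta_{pq}-t_{cp}\wedge t_{cq}.
$$
By Lemma 3(c), (d) and $N=0$, we have $\Theta^D_{pq}[\sigma_{12}]=0$. By Lemma 3(e), $B_{abcd}=f(\delta_{ac}\delta_{bd}-\delta_{ad}\delta_{bc})$, so
$$
\Theta^D_{cd}[\sigma_{12}]=K_{12cd}-B_{12cd}=(\lambda+f)(\delta_{1c}\delta_{2d}-\delta_{1d}\delta_{2c}).
$$
With (5.2), this gives $R^D[\sigma_{12}]=\frac32f\,\sigma_{12}$.

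The curvature of $D$ annihilates the $D$-parallel tensor $t_{ap}\otimes\sigma_{ap}$. Since $f>0$,
$$
\sigma_{12}t_{ap}\otimes\sigma_{ap}+t_{ap}\otimes[\sigma_{12},\sigma_{ap}]=0 .
$$
But the coefficient of $\sigma_{34}$ on the left is $\sigma_{12}u_3\ne0$. This contradiction proves the proposition. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Integrating (4.2) over $M$ gives $\mathcal E\equiv0$. By Proposition 5, $t\equiv0$, so $\nabla\Omega=0$. ∎

**Proof of Theorem B.** Let $\varphi$ be a Lipschitz function with $0\le\varphi\le1$ and $|\nabla\varphi|\le1/r$, equal to 1 on $B_r$ and to 0 outside $B_{2r}$.

Assume condition 1. By (4.2), the bound on $W$ and the Cauchy–Schwarz inequality,
$$
\int\varphi^2\mathcal E=-2\int\varphi\langle\nabla\varphi,W\rangle\le C\Big(\int_{B_{2r}\setminus B_r}\varphi^2\mathcal E\Big)^{1/2}\Big(r^{-2}\int_{B_{2r}}\nu\Big)^{1/2}.
$$
The last factor is bounded as $r\to\infty$. Hence $\int\varphi^2\mathcal E$ is bounded, and $\mathcal E$ is integrable. The right side therefore tends to zero, so $\mathcal E\equiv0$. Proposition 5 gives $\nabla\Omega=0$.

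It remains to show that each of conditions 2 and 3 implies condition 1. By (4.3), the bounds $\nu\le C\mathcal H^{1/2}$ and $|W_0|\le C\mathcal H^{3/4}$, and Young's inequality,
$$
\begin{aligned}
\int\varphi^4\mathcal H&=-2\lambda\int\varphi^4\nu+4\int\varphi^3\langle\nabla\varphi,W_0\rangle\\
&\le\tfrac12\int\varphi^4\mathcal H+C(\lambda^2+r^{-4})\operatorname{vol}B_{2r}.
\end{aligned}
$$
So $\int_{B_r}\nu^2\le C(\lambda^2+r^{-4})\operatorname{vol}B_{2r}$. By the Cauchy–Schwarz inequality,
$$
\int_{B_r}\nu\le C(|\lambda|+r^{-2})\operatorname{vol}B_{2r}.
$$
This is $O(r^2)$ under condition 2 or 3. ∎

## 7. Proof of Theorem C

We construct two $\mathrm{Sp}(2)\mathrm{Sp}(1)$-structures with the same metric. The first is parallel, and the second is only closed. The first is modelled on Alekseevsky's solvable description of $\mathrm G_{2(2)}/\mathrm{SO}(4)$ [Al], written in a coframe of c-map type [FS]. The second comes from a non-integrable almost Kähler structure on the group, in the spirit of [ADM]. We verify directly everything we need.

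**The group.** Put
$$
v=e^1+ie^2,\quad u=e^3+ie^4,\quad w=e^5+ie^6,\quad y=e^7+ie^8,\quad\vartheta=\tfrac i{\sqrt3}e^6,
$$
and consider the structure equations
$$
\begin{aligned}
dv&=-v\wedge\bar v+u\wedge\bar u-y\wedge\bar y,\\
dw&=-2\vartheta\wedge w,\\
du&=(e^1-3\vartheta)\wedge u+w\wedge y,\\
dy&=(e^1-\vartheta)\wedge y+\bar w\wedge u+\tfrac2{\sqrt3}\,w\wedge\bar y .
\end{aligned}\tag{7.1}
$$
They imply $de^1=de^5=0$, $d(w\wedge\bar w)=0$ and $d\vartheta=-\frac13w\wedge\bar w$. Hence $d^2w=0$ and
$$
d^2u=(-3\,d\vartheta-w\wedge\bar w)\wedge u=0,\qquad d^2y=\big(-d\vartheta+(1-\tfrac43)w\wedge\bar w\big)\wedge y=0 .
$$
With $\chi=\bar u\wedge w\wedge y-u\wedge\bar w\wedge\bar y$, we also have
$$
\begin{gathered}
d(u\wedge\bar u)=2e^1\wedge u\wedge\bar u+\chi,\qquad d(y\wedge\bar y)=2e^1\wedge y\wedge\bar y+\chi,\\
d(v\wedge\bar v)=2e^1\wedge(u\wedge\bar u-y\wedge\bar y).
\end{gathered}\tag{7.2}
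$$
These give $d^2v=0$. So (7.1) defines a real Lie algebra. Let $M$ be the corresponding simply connected Lie group. The metric $g=\sum(e^j)^2$ is left-invariant, and hence complete.

**The metric is Einstein.** Let $\Omega_0$ be the structure with adapted coframe $e^1,\dots,e^8$. Its 2-forms are
$$
\omega_1=\tfrac i2(v\wedge\bar v+u\wedge\bar u+w\wedge\bar w+y\wedge\bar y),\qquad\psi:=\omega_2+i\omega_3=v\wedge u+w\wedge y .
$$
Put $\phi=e^2+\sqrt3\,e^6$. From (7.1) and (7.2),
$$
d\omega_1=i(\bar u\wedge\psi-u\wedge\bar\psi),\qquad d\psi=2i\,u\wedge\omega_1-i\phi\wedge\psi .
$$
In real terms,
$$
\begin{aligned}
d\omega_1&=2e^4\wedge\omega_2-2e^3\wedge\omega_3,\\
d\omega_2&=-2e^4\wedge\omega_1+\phi\wedge\omega_3,\\
d\omega_3&=2e^3\wedge\omega_1-\phi\wedge\omega_2 .
\end{aligned}
$$
The matrix of coefficients is skew, so $d\Omega_0=0$. By (S2), $\Omega_0$ is parallel. Hence $g$ is Einstein.

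To find the Einstein constant, write $e^1=dr$. By (7.1), $\operatorname{Hess}r=\frac12\mathcal L_{e_1}g$ is diagonal with constant entries $(0,2,1,1,0,0,1,1)$. Bochner's formula gives $\mathrm{Ric}(e_1,e_1)=-|\operatorname{Hess}r|^2=-8$.

**The second structure.** Let $\Omega$ be the structure obtained by using the complex coframe $(v,\bar y,w,\bar u)$ in place of $(v,u,w,y)$. It induces the same metric $g$. With $\Xi=\operatorname{Re}(v\wedge u\wedge\bar w\wedge\bar y)$, we have
$$
\begin{aligned}
\Omega_0&=\tfrac12(e^{12}+e^{34}+e^{56}+e^{78})^2+2e^{1234}+2e^{5678}+\Xi,\\
\Omega&=\tfrac12(e^{12}-e^{34}+e^{56}-e^{78})^2-2e^{1278}-2e^{3456}-\Xi .
\end{aligned}
$$
Adding these gives
$$
\Omega=-\Omega_0-\varpi\wedge\varpi,\qquad\varpi=e^{12}-e^{34}-e^{56}+e^{78}.
$$
The form $\varpi=-\frac i2(dv+w\wedge\bar w)$ is closed, so $d\Omega=0$.

Suppose that $\nabla\Omega=0$. Then $\varpi\wedge\nabla_X\varpi=0$ for all $X$. In dimension 8, wedging with a non-degenerate 2-form is injective on 2-forms, so $\nabla\varpi=0$. The almost complex structure determined by $g$ and $\varpi$ is then integrable. Its $(1,0)$-forms are spanned by $v,\bar u,\bar w,y$. But by (7.1), $dy$ has the non-zero $(0,2)$-component $\frac2{\sqrt3}w\wedge\bar y$. This contradiction shows that $\nabla\Omega\ne0$. ∎

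**Remark.** For complete manifolds the conjecture is therefore true when $\lambda>0$, by Myers' theorem and the compact case, and false when $\lambda<0$. When $\lambda=0$, Theorem B proves it for volume growth at most $r^4$. We leave the remaining complete Ricci-flat case open.
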